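\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lema}[thm]{Lemma}
\newtheorem*{main}{Main Theorem}
\newtheorem*{prob}{Growth and Torsion Problem}
\newtheorem*{ky}{Lemma 5.1}
\newtheorem*{spi}{Spiral Theorem}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\inn}{\operatorname{in}}
\newcommand{\out}{\operatorname{out}}
\newcommand{\fld}[1]{\mathsf{#1}}

\begin{document}

\title[Growth and torsion are undecidable]{Growth and torsion of bounded automaton groups are undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Finite automata generate the best known examples of infinite torsion groups and of groups of intermediate growth. Grigorchuk, Nekrashevych and Sushchanskii asked whether these two properties can be recognized from the automaton by an algorithm.

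We show that neither can, even for bounded automata, whose groups are amenable and have decidable order and finiteness problems. The proof adapts the counting of intersections with a periodic separating arc that Wang and Zhang used for curves under a polynomial. For the automata we construct, either a fixed number of pullbacks removes a definite proportion of the crossings of every long word, or there is an infinite \emph{spiral} all of whose pullbacks with crossings are again spirals. Such spirals encode tilings of the hyperbolic plane, and periodic ones encode halting computations.
\end{abstract}

\maketitle

\section{Introduction}

Groups generated by finite automata are a main source of examples for the problems of Burnside and Milnor, and they enter holomorphic dynamics as iterated monodromy groups; see \cite{BP,BuP,G1,G2,GNS,HM,N1}. Such a group is given by a finite table, so one may hope to read its basic properties from that table. The following is part of the list of algorithmic problems of Grigorchuk, Nekrashevych and Sushchanskii \cite[\S7.2]{GNS}.

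\begin{prob}
Is there an algorithm which decides whether the group generated by a given finite automaton has intermediate growth? Is there one which decides whether it is a torsion group?
\end{prob}

Several neighboring problems have been settled. \v Suni\'c and Ventura found automaton groups with undecidable conjugacy problem \cite{SV}. Gillibert proved that finiteness is undecidable for automaton semigroups \cite{Gi1}. The order problem for automaton groups was shown to be undecidable by Gillibert \cite{Gi2} and by Bartholdi and Mitrofanov \cite{BM}.

The picture is different for the \emph{bounded} automata of Sidki \cite{Si}. This class contains the automata of the first Grigorchuk group and of the iterated monodromy groups of post-critically finite polynomials. Their groups are amenable \cite{BKN}, the order of an element is computable \cite{BBSZ}, and finiteness of the group is decidable \cite{BW}; see also \cite{B} for recent work on their orbits. For growth there are sufficient conditions. One shows that most words become shorter when they are replaced by their sections, and estimates the number of those that never do \cite{BP,BNZ,BuP,F,G2}. These conditions leave the incompressible words to be analyzed for each automaton or family in turn. We know of no earlier answer to either question above, for bounded or for arbitrary automata.

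Our starting point is the work of Wang and Zhang on the pullback of curves by a polynomial \cite{WZ}. They show that a curve which keeps almost all of its intersections with a periodic arc must consist mostly of long spirals. We use their mechanism to force the incompressible words of an automaton into a rigid shape, and then make that shape carry a computation.

Let us fix the terminology. Let $X$ be a finite alphabet and $X^*$ the rooted tree of finite words. Automorphisms act on the right, and the \emph{section} $g|_x$ of $g$ at $x\in X^*$ is defined by $(xy)^g=x^g\,y^{g|_x}$.

\begin{defi}
An \emph{automaton} is a finite set $S$ of automorphisms of $X^*$ closed under taking sections. It is given by the table of all $x^s$ and $s|_x$ for $s\in S$, $x\in X$. It is \emph{bounded} if the number of $x\in X^n$ with $s|_x\ne1$ is bounded independently of $n$ and $s\in S$.
\end{defi}

We write $G(S)$ for the group generated by $S$, and $\gr(r)$ for the number of its elements of word length at most $r$. The growth is \emph{intermediate} if $\gr(r)^{1/r}\to1$ and $\gr$ is not bounded by a polynomial.

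\begin{main}
No algorithm decides whether the group generated by a bounded automaton has intermediate growth, and none decides whether it is a torsion group. More precisely:
\begin{enumerate}
\item There is a computable sequence of bounded automata $S_i$ such that each $G(S_i)$ either has exponential growth, with $\gr(2r+1)\ge2^r$ for all $r$, or has intermediate growth, with $\gr(r)\le\exp(C_ir^{\alpha_i})$ for some $C_i>0$ and $\alpha_i<1$. The set of $i$ for which the first case occurs is not recursive.
\item From a Turing machine $\mathcal M$ one can compute a bounded automaton whose group contains a free subsemigroup of rank two if $\mathcal M$ halts on the blank tape, and is an infinite torsion group if it does not.
\end{enumerate}
\end{main}

Let us note some consequences. In (1) the rate $\lim\gr(r)^{1/r}$ is either $1$ or at least $\sqrt2$, so it cannot even be approximated by an algorithm. By (2), the existence of a free subsemigroup is undecidable too. All states of our automata have finite order, so the semigroup they generate is the whole group. The theorem therefore holds for automaton semigroups as well.

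The construction uses large alphabets and Schreier graphs with many cycles, so it does not answer the following question.

\medskip
\noindent\textbf{Question.} Is the growth type decidable for iterated monodromy groups of post-critically finite polynomials of arbitrary degree?

\tableofcontents

\section{The idea of the proof}

We first recall the argument of \cite[\S5]{WZ}. An iterate $F$ of a polynomial maps a separating arc $L$ homeomorphically onto itself, so pulling a curve back by $F$ cannot increase its intersection number with $L$. A second preimage $L'$ of $L$ runs parallel to $L$. If a strand of the pulled back curve crosses $L$ and turns around before it reaches $L'$, then it can be removed. Hence a curve that loses nothing must send every strand across the strip between $L$ and $L'$, and this is a very strong restriction.

Our group is generated by two finite subgroups $A$ and $B$, and the $B$-letters of a word are called its \emph{crossings}. A distinguished letter $o\in X$ plays the role of $L$. Each crossing survives in exactly one section of the word, the one which passes through $o$ at that moment. In place of the single arc $L'$ we put a long row of \emph{gates}. A strand that finds a gate closed makes a \emph{U-turn} and comes back to $o$ with nothing in between, so that two crossings merge. We call a word \emph{tight} if no such merging occurs at any level. The gates are designed so that the following holds.

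\begin{ky}
Every tight bi-infinite word is a spiral.
\end{ky}

A spiral is the word $\cdots baba\cdots$ in which each letter $b$ carries a label from a finite set. A strand of a spiral reads labels as it passes the gates, and from them it writes the labels of the next level. Tightness at all levels thus becomes a recurrence for the labels, which we call a \emph{cascade}.

\begin{spi}
There is a tight bi-infinite word if and only if the cascade has a solution. There is a periodic one if and only if the cascade has a periodic solution.
\end{spi}

If there is no solution, the number of crossings decays exponentially under pullback, as in \cite{WZ}, and the growth is subexponential. If there is a solution, we can attach a free bit to every crossing, and the growth is exponential. An element of infinite order gives a periodic solution.

It remains to choose the cascade so that its solutions describe tilings of the hyperbolic plane. The difficulty is that a level determines the next one, while a row of tiles does not determine the row above it. However, the next level is $d$ times coarser and a label has only $O(\log d)$ bits. So each level has room for a complete description of the next, including the description that the next level holds of its own successor. This is done in Section~8.

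Besides \cite{WZ}, we rely on several earlier ideas. The passage from loss of length to subexponential growth and torsion is Grigorchuk's \cite{G1,G2}. Modified dihedral actions and the counting of traverses along a line appear in \cite{N2,BNZ}, and the free bits are lamps in the spirit of \cite{BE}. Tilings were applied to automaton semigroups in \cite{Gi1}. Our gates load and unload a register as in reversible computation \cite{Be}. Storing each level of a hierarchy inside the level below goes back to G\'acs \cite{Ga}; see also \cite{DRS}.

\section{Automata and tiles}

Sections satisfy $(gh)|_x=g|_x\,h|_{x^g}$. An automorphism is \emph{rooted} if its sections at all letters are trivial; it is then just a permutation of $X$.

\begin{lema}\label{prod}
From bounded automata $S$ and $S'$ one can compute a bounded automaton, with a copy of $S\cup S'$ as its nontrivial states, which generates $G(S)\times G(S')$.
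\end{lema}

\begin{proof}
Take the disjoint union of the alphabets, and let each state fix the letters of the other alphabet with trivial section. An element of $G(S)$ or $G(S')$ then acts on the longest prefix written in its own alphabet. Both actions are faithful, and they move disjoint sets of words.
\end{proof}

We will apply this to the first Grigorchuk group $\mathcal G$. It is generated by a bounded automaton and is an infinite torsion group. Its growth is superpolynomial and at most $\exp(Cr^\alpha)$ for some $\alpha<1$ \cite{G1,G2}.

A \emph{tile system} is a finite set $T$ with relations $H,R_0,R_1\subset T\times T$ and subsets $T_+,T_-\subset T$. A \emph{strip of height $h\ge1$} is a family of rows $\tau_0,\dots,\tau_h:\Z\to T$ such that
\[
(\tau_i(k),\tau_i(k+1))\in H,\qquad (\tau_i(2k+\epsilon),\tau_{i+1}(k))\in R_\epsilon\quad(\epsilon=0,1)
\]
whenever the terms are defined. It is \emph{closed} if $\tau_0$ takes values in $T_-$ and $\tau_h$ in $T_+$. If the top row of one strip is a translate of the bottom row of another, the two can be stacked after re-indexing.

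These strips are pieces of the binary tiling of the hyperbolic plane. By compactness, a set of tiles covers that plane exactly when it has strips of all heights. The undecidability of the tiling problem in the hyperbolic plane, due to Kari and to Margenstern \cite{Ma}, takes the following form in Kari's version.

\begin{thm}[Kari \cite{Ka}]\label{kari}
No algorithm decides from $(T,H,R_0,R_1)$ whether there are strips of all heights.
\end{thm}

For torsion we need only an easy seeded version, of the kind first considered by Robinson \cite{Ro}.

\begin{lema}\label{seed}
From a Turing machine $\mathcal M$ one can compute a tile system with the following properties.
\begin{enumerate}
\item If there is a closed strip, then $\mathcal M$ halts on the blank tape.
\item If $\mathcal M$ halts, then for every large $h$ there is a closed strip of height $h$ in which each $\tau_i$ has period $2^{h-i}$.
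\item In a strip of height $h$, the row $\tau_0$ has no period $p\le 2^h/3$.
\end{enumerate}
\end{lema}

\begin{proof}
We may assume that the tape is one-sided, that the head does not move in the first step, and that a halted configuration is its own successor. Let $C_k$ be the configuration at time $k-1$, written on the first $k$ squares with the state attached to the scanned symbol. Then $C_{k+1}$ is the successor of $C_k$ followed by a blank $\square$. Take a nondeterministic letter-to-letter transducer, with initial state $q_0$ and final state $q_1$, which turns a configuration into its successor of the same length and into nothing else.

A tile is a tuple (left color, right color, symbol, lower symbol $0$, lower symbol $1$). The relation $H$ asks that adjacent colors agree. The relation $R_\epsilon$ asks that the symbol of the lower tile be the lower symbol $\epsilon$ of the upper tile. Using new symbols $\circ$, $\$$ and $*$, we take the tiles
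\[
(p,q,s,s',\circ),\quad (p,p,\circ,\circ,\circ),\quad (q_1,q_0,\$,\square,\$),\quad (q_0,q_0,*,C_1,\$).
\]
There is one tile of the first kind for each transition from $p$ to $q$ which reads $s$ and writes $s'$, and one of the second kind for each state $p$. Let $T_+$ consist of the last tile, and $T_-$ of the tiles whose symbol carries no non-halting state of $\mathcal M$.

Suppose the top row is in $T_+$. By induction, the $2^k$ tiles at depth $k\ge1$ below each top tile spell $C_k\$$ once the symbols $\circ$ are deleted. Such rows exist for all $k$, and they have period $2^k$ if we use the same run of the transducer below every top tile. This gives (1) and (2).

Finally, add a bit to each tile, to be copied by $R_0$ and flipped by $R_1$. This preserves (1) and (2). Now $\tau_0$ contains a Thue--Morse block of length $2^h$. These blocks are cube-free \cite[Chapter~2]{Lo}, which gives (3).
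\end{proof}

\section{A specific automaton}

Let $V=\mathbb F_2^m$, let $d\ge4(m+3)$ be a multiple of $4$, and put
\[
J=\{m+2,\dots,d/4-1\}.
\]
A \emph{table} is a family $\phi=(\phi_j)_{j\in J\cup-J}$ of arbitrary maps $V\to V$. Tables form a vector space over $\mathbb F_2$. The \emph{mirror} of $\phi$ is the table $\bar\phi$ with $\bar\phi_j=\phi_{-j}$.

\begin{defi}
A \emph{cascade} consists of $m$ and $d$ as above, a subset $W\subset V$, and a mirror invariant affine space $\Lambda$ of tables. We require that the linear space $\Lambda_0=\Lambda+\Lambda$ contain a nonzero table which vanishes on $W$.

A \emph{solution} consists of tables $\phi^t\in\Lambda$, $t\in\Z$, and maps $v_n:\Z\to W$, $n\ge0$, such that for all $n$ and $t$,
\begin{equation}\label{rec}
v_{n+1}(t)=\sum_{j\in J}\phi_j^{t+jd^n}\bigl(v_n(t+jd^n)\bigr)
=\sum_{j\in -J}\phi_j^{t+jd^n}\bigl(v_n(t+jd^n)\bigr).
\end{equation}
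We call these the \emph{forward} and the \emph{backward} sum. The solution is \emph{periodic} if $\phi^t$ and $v_0(t)$ are periodic in $t$. A common period of these two is then a period of every $v_n$.
\end{defi}

We now attach an automaton to a cascade. Let
\[
X=\{0,\dots,d-1\}\times V,\qquad o=(0,0).
\]
The two coordinates of a letter are its \emph{position} and its \emph{register}. For $1\le g<d/2$, \emph{gate} $g$ is the pair of positions $\{2g-1,2g\}$. The positions $0$ and $d-1$ belong to no gate. In the following definitions, letters not mentioned are fixed and sections not mentioned are trivial.

\begin{itemize}
\item The rooted automorphism $a$ exchanges $(2i,r)$ and $(2i+1,r)$ for all $i$ and $r$.
\item For $v\in V$, the automorphism $c_v$ is rooted. At gate $2j$ with $j\le m$, it exchanges the two positions, keeping the register, if the $j$-th coordinate of $v$ is $1$. At gate $2j$ with $j>m$, it adds $v$ to the register.
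\item For $\phi\in\Lambda$, the automorphism $b_\phi$ exchanges $(2g-1,r)$ and $(2g,r)$ for every gate $g$ and every $r$, except when $g=2m+2$ and $r\notin W$. Its sections are
\[
b_\phi|_o=b_\phi,\qquad b_\phi|_{(d-1,r)}=a,
\]
and, for $j\in J$,
\[
b_\phi|_{(4j-1,r)}=c_{\phi_j(r)},\qquad b_\phi|_{(4j,r)}=c_{\phi_{-j}(r)}.
\]
\item For $\psi\in\Lambda_0$, the automorphism $l_\psi$ fixes $X$. Its sections are $l_\psi|_o=l_\psi$ and, for $j\in J$,
\[
l_\psi|_{(4j-1,r)}=c_{\psi_j(r)},\qquad l_\psi|_{(4j,r)}=c_{\psi_{-j}(r)}.
\]
\end{itemize}

The $c_v$ form a group $C\cong V$. It moves only letters in positions $\equiv0,3\pmod4$, while $aCa$ moves only letters in positions $\equiv1,2\pmod 4$. Both groups fix $o$. Hence $A=\langle a,C\rangle$ is the wreath product $C\wr\Z/2$, and
\begin{equation}\label{A}
\text{each element of $A$ either fixes $o$ or is uniquely of the form $c_p\,a\,c_q$.}
\end{equation}
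Let $B$ be the set of all $b_\phi$ and $l_\psi$. Comparing the actions on $X$ and the sections, we get
\[
b_\phi b_{\phi'}=l_{\phi+\bar\phi'},\quad l_\psi b_\phi=b_{\psi+\phi},\quad
b_\phi l_\psi=b_{\phi+\bar\psi},\quad l_\psi l_{\psi'}=l_{\psi+\psi'}.
\]
So $B$ is a finite group. Each $\beta\in B$ fixes $o$, has $\beta|_o=\beta$, and has its other first level sections in the rooted group $A$. Thus $S=A\cup B$ is a bounded automaton. We call $G=G(S)$ the group of the cascade.

The Main Theorem reduces to the following two lemmas.

\begin{lema}\label{group}
Let $G$ be the group of a cascade.
\begin{enumerate}
\item If there is no solution, then $\gr(r)\le\exp(C_0r^\alpha)$ for some $C_0>0$ and $\alpha<1$.
\item If there is a solution, then $\gr(2r+1)\ge2^r$ for all $r$.
\item If there is a periodic solution, then $G$ contains a free subsemigroup of rank two.
\item If there is no periodic solution, then $G$ is a torsion group.
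\end{enumerate}
\end{lema}

\begin{lema}\label{sim}
From a tile system one can compute a cascade with the following properties.
\begin{enumerate}
\item If $T_+=\emptyset$, the cascade has a solution if and only if there are strips of all heights.
\item For the tile system of Lemma~\ref{seed}, the cascade has a periodic solution if and only if $\mathcal M$ halts.
\end{enumerate}
\end{lema}

Indeed, given a tile system, let $G$ be the group of its cascade, and form the automaton of $G\times\mathcal G$ by Lemma~\ref{prod}. This group is infinite and has superpolynomial growth, and it inherits each conclusion of Lemma~\ref{group}. Part (1) of the Main Theorem follows from Theorem~\ref{kari} by enumerating the tile systems with $T_+=\emptyset$. Part (2) follows by using the tile system of Lemma~\ref{seed}.

\section{U-turns}

Fix a cascade. A \emph{word} is a formal product
\[
w=\alpha_0\beta_1\alpha_1\cdots\beta_n\alpha_n,\qquad \alpha_t\in A,\quad\beta_t\in B.
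\]
We call the $\beta_t$ its \emph{crossings}, $\alpha_1,\dots,\alpha_{n-1}$ its \emph{links}, and $\alpha_0,\alpha_n$ its \emph{ends}. We think of $t$ as time. For $g\in G$, let $N(g)$ be the least number of crossings in a word representing $g$. It is at most the word length of $g$.

The \emph{strand} of $w$ starting at $x\in X$ is the sequence of images of $x$ under the prefixes of $w$. Replace each factor of $w$ by its section at the current point of the strand. A crossing met at $o$ is unchanged, and we keep it as a crossing. All the other sections lie in $A$, and we multiply together those which are consecutive. The resulting word $w|_x$ represents the section at $x$, and we call it a \emph{pullback} of $w$. Iterating, we obtain the pullbacks $w|_x$, $x\in X^k$, of \emph{level} $k$. The word $w$ is its own pullback of level $0$.

At any time exactly one strand is at $o$. So each crossing of $w$ survives in exactly one pullback of each level, and
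\[
\sum_{x\in X^k}N(g|_x)\le N(g).
\]
If a link is trivial, the two adjacent crossings can be merged. Note also that a trivial link persists: the same two crossings are joined by a trivial link in a pullback of each deeper level.

Strands and pullbacks are defined in the same way for bi-infinite words. A word is \emph{tight} if none of its pullbacks has a trivial link. A link of a pullback depends only on the part of $w$ between its two crossings. Hence a bi-infinite word is tight if and only if all its finite subwords are.

A \emph{spiral} is a bi-infinite word of the form
\[
\prod_{t\in\Z}\bigl(c_{v(t)}\,b_{\phi^t}\,c_{v(t)}\,a\bigr),\qquad \phi^t\in\Lambda,\quad v(t)\in W.
\]
Its links are the nontrivial elements $c_{v(t)}\,a\,c_{v(t+1)}$. By \eqref{A}, the word determines the \emph{labels} $v(t)$.

\begin{lema}\label{uturn}
Every tight bi-infinite word is a spiral.
\end{lema}

\begin{proof}
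A link which fixes $o$ gives a trivial link at level one. So by \eqref{A} we can write the word as
\[
\prod_t(\gamma_t\,a),\qquad \gamma_t=c_{q(t)}\,\beta_t\,c_{p(t)}.
\]
Call gate $g$ \emph{open} at time $t$ if $\gamma_t$ exchanges $(2g-1,0)$ and $(2g,0)$, and \emph{closed} if $\gamma_t$ fixes $(2g-1,0)$.

Let $g\le2m+2$, and suppose the gates before $g$ are open at all times. We claim that gate $g$ is never closed. Suppose it is closed at time $t$. The strand which is at $o$ at time $t-g$ passes the gates $1,\dots,g-1$ and is at $(2g-1,0)$ at time $t$. There it makes a U-turn. It passes the same gates in the opposite order and is back at $o$ at time $t+g$. All the sections that it meets in between are trivial. So its pullback has a trivial link, a contradiction.

We apply the claim to $g=1,\dots,2m+2$ in turn. Gate $1$ is closed if $\beta_t$ is some $l_\psi$. Hence $\beta_t=b_{\phi^t}$ for all $t$, and all odd gates are always open. For $j\le m$, gate $2j$ is open if $p(t)$ and $q(t)$ have the same $j$-th coordinate, and closed otherwise. Hence $p(t)=q(t)$; call this vector $v(t)$. Finally, gate $2m+2$ is closed if $v(t)\notin W$. The lemma follows.
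\end{proof}

\section{The pullback of a spiral}

For a spiral with tables $\phi^t$ and labels $v(t)$, put
\[
v^+(t)=\sum_{j\in J}\phi_j^{t+2j}\bigl(v(t+2j)\bigr),\qquad
v^-(t)=\sum_{j\in-J}\phi_j^{t+2j}\bigl(v(t+2j)\bigr).
\]

\begin{lema}\label{return}
In a spiral, the strand which is at $o$ at time $t$ is next at $o$ at time $t+d$. Its route does not depend on the tables, and along it the tables are evaluated only at points of $W$. The link which it contributes to the pullback is
\[
c_{v^+(t)}\,a\,c_{v^-(t+d)}.
\]
\end{lema}

\begin{proof}
All gates are always open. So the strand passes gate $g$ outward at time $t+g$, is at $(d-1,0)$ at time $t+d/2$, and passes gate $g$ inward at time $t+d-g$. At $(d-1,0)$ it meets the section $a$.

The only other nontrivial sections occur at the gates $2j$ with $j\in J$. Suppose the strand passes such a gate at time $s$. The first factor $c_{v(s)}$ sets its register to $v(s)$. Then $b_{\phi^s}$ takes it across, and the second factor $c_{v(s)}$ clears the register. The section met is $c_{\phi^s_j(v(s))}$ on the way out and $c_{\phi^s_{-j}(v(s))}$ on the way back. Multiplying these sections gives the formula.
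\end{proof}

\begin{spi}
There is a tight bi-infinite word if and only if the cascade has a solution. There is a periodic one if and only if the cascade has a periodic solution.
\end{spi}

\begin{proof}
We number the crossings of a pullback by their times in the original word. Suppose that the pullbacks of level $n$ which contain crossings are spirals, one for each progression $t+d^n\Z$. Let $\tilde v_n(t)$ be the label of crossing $t$ at this level. By Lemma~\ref{return}, the pullbacks of level $n+1$ which contain crossings are bi-infinite words, one for each progression $t+d^{n+1}\Z$. By \eqref{A} they are all spirals, with labels $\tilde v_{n+1}$, if and only if $\tilde v_{n+1}$ takes values in $W$ and
\begin{equation}\label{rec2}
\tilde v_{n+1}(t)=\sum_{j\in\pm J}\phi_j^{t+2jd^n}\bigl(\tilde v_n(t+2jd^n)\bigr)
\end{equation}
for each of the two signs.

Pullbacks of a tight word are tight, and spirals have no trivial links. So by Lemma~\ref{uturn} and induction, the tight bi-infinite words are exactly the spirals whose labels $\tilde v_0$ extend to a $W$-valued solution of \eqref{rec2}. The system \eqref{rec2} consists of two independent copies of \eqref{rec}, one on the even integers and one on the odd integers. Both assertions follow.
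\end{proof}

\section{Proof of Lemma~\ref{group}}

We begin with the analogue for words of the exponential decay in \cite{WZ}.

\begin{lema}\label{decay}
Suppose the cascade has no solution. Then there is an integer $K\ge2$ such that, with $\eta=1-1/K$ and $Q=|X|^K$,
\[
\sum_{x\in X^{Ks}}N(g|_x)\le\eta^sN(g)+Q^s\qquad\text{for all }g\in G,\ s\ge0.
\]
\end{lema}

\begin{proof}
There is $K\ge2$ such that every word with $K$ crossings has a trivial link at level $K$. Otherwise, since $A$ and $B$ are finite and trivial links persist, a limit of longer and longer words would be a tight bi-infinite word. This is excluded by the Spiral Theorem.

A word with $n$ crossings contains $\lfloor n/K\rfloor$ disjoint subwords with $K$ crossings. Each of them yields its own trivial link at level $K$. After merging, at most $n-\lfloor n/K\rfloor\le\eta n+1$ crossings remain. We apply this estimate $s$ times, to all the sections at once, and use $1+Q+\dots+Q^{s-1}\le Q^s$.
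\end{proof}

\emph{Proof of} (1). Given $r\ge1$, take the least $s$ with $\eta^sr\le Q^s$. Then $Q^s\le Qr^\alpha$, where $\alpha=\log Q/\log(Q/\eta)<1$. An element $g$ with $N(g)\le r$ is determined by two sets of data. The first is the list of permutations of $X$ which it induces at the fewer than $Q^s$ vertices above level $Ks$. The second is the list of its $Q^s$ sections at level $Ks$, which by Lemma~\ref{decay} can be written as words with at most $2Q^s$ crossings in total. Together they form a string of length $O(Q^s)$ in a fixed finite alphabet. This proves (1).

\medskip
\emph{Proof of} (2). Take a tight spiral with tables $\phi^t$ and labels $v(t)$, and a nonzero $\psi\in\Lambda_0$ which vanishes on $W$. Adding $\psi$ to any of the tables does not affect \eqref{rec2}. So the spiral stays tight, with the same labels at all levels. For $\epsilon\in\{0,1\}^r$ let $g_\epsilon$ be represented by the word
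\[
w_\epsilon=\prod_{t=1}^r\bigl(c_{v(t)}\,b_{\phi^t+\epsilon_t\psi}\,c_{v(t)}\,a\bigr).
\]
Its word length is at most $2r+1$.

Fix $t$, and consider the pullback $w_\epsilon|_x$ of level $n$ which contains crossing $t$. Apart from its ends, it is a subword of a spiral of level $n$. By Lemma~\ref{return} and induction on $n$, the vertex $x$ and the links and ends of this pullback do not depend on $\epsilon$. Once $d^n>r$ it has a single crossing, and so
\[
g_\epsilon|_x=\alpha'\,b_{\phi^t+\epsilon_t\psi}\,\alpha''
\]
with $\alpha',\alpha''\in A$ independent of $\epsilon$. Distinct tables give distinct elements of $B$. Thus $g_\epsilon$ determines every $\epsilon_t$, which proves (2).

\medskip
\emph{Proof of} (3). Now take the spiral to be periodic. Let $g_0$ be represented by one period, and $g_1$ by the same word with $\psi$ added to its first table. By the proof of (2), distinct positive words in $g_0,g_1$ of the same length represent distinct elements. Suppose that positive words $u,u'$ of lengths $k<k'$ represent the same element. For $i=0,1$ the words $ug_iu'$ and $u'g_iu$ have the same length and the same value, so they coincide. The $(k+1)$-st letter of $u'$ is then both $g_0$ and $g_1$, which is absurd.

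\medskip
\emph{Proof of} (4). Suppose $G$ has elements of infinite order, and choose one, $g$, with $n=N(g)$ minimal. Then $n\ge1$, since $A$ is finite. After a conjugation, $g$ is represented by $w=\beta_1\alpha_1\cdots\beta_n\alpha_n$. By the Spiral Theorem it suffices to show that the periodic word $\cdots www\cdots$ is tight.

Fix a level $k$. For each cycle of $g$ on $X^k$, choose a point $x$ on it and form the pullback $w^q|_x$, where $q$ is the length of the cycle. These words have $n$ crossings in total. At least one of them, say $w'$, represents an element of infinite order. By minimality $w'$ contains all $n$ crossings. So every pullback of level $k$ of the periodic word either has no crossings or is a shift of $\cdots w'w'w'\cdots$. If the latter had a trivial link, a conjugate of the element represented by $w'$ would need fewer than $n$ crossings, or would lie in the finite group $B$ when $n=1$. Both are impossible. This completes the proof of Lemma~\ref{group}. \qed

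\section{Proof of Lemma~\ref{sim}}

Fix a tile system. Let $d=2^e$, with $e$ to be specified below. We first group the tiles into columns.

A \emph{cell} consists of a \emph{clock} $k\in\{0,\dots,d\}$, tiles $s_0,\dots,s_e\in T$, and two flags, called \emph{bottom} and \emph{top}. A cell with $k=d$ is a \emph{spacer}. If $k=\sum_{i<e} k_i2^i<d$ in binary, we require $(s_i,s_{i+1})\in R_{k_i}$ for all $i<e$. We require $s_0\in T_-$ if the bottom flag is raised, and $s_e\in T_+$ if the top flag is raised.

A cell $u'$ \emph{follows} a cell $u$ if they have the same flags and one of the following holds.
\begin{itemize}
\item $k=d-1$, $k'=d$, and the two cells have the same tiles.
\item Either $k'=k+1<d$, or $k'=0$ and $k\ge d-1$. Moreover $(s_i,s_i')\in H$ when $2^i$ divides $k'$, and $s_i=s'_i$ otherwise.
\end{itemize}
A \emph{row of cells} is a bi-infinite sequence in which each cell follows the previous one. It consists of runs with clocks $0,\dots,d-1$, separated by at most one spacer. Delete the spacers, and number the remaining cells by consecutive integers $\kappa\equiv k\pmod d$. Setting $\tau_i(\lfloor\kappa/2^i\rfloor)=s_i$, we obtain a strip of height $e$. We also define
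\[
\inn(u)=\begin{cases}\star&\text{bottom flag raised},\\ \#&\text{otherwise, if }k=d,\\ s_0&\text{otherwise},\end{cases}
\quad
\out(u)=\begin{cases}\star&\text{top flag raised},\\ \#&\text{otherwise, if }k=d,\\ s_e&\text{otherwise}.\end{cases}
\]

Now we define the cascade. The coordinates of $V=\mathbb F_2^m$ are divided into seven fields. Four of them are \emph{free}, and span a subspace $F\subset V$:
\begin{itemize}
\item $\fld{cell}$ and $\fld{next}$ are each as long as a fixed binary code for cells;
\item $\fld{note}$ codes a subset of $[-d,d]\cap\Z$ which is a union of at most twelve intervals;
\item $\fld{tag}$ codes an element of $\{0,1,2,3\}$.
\end{itemize}
The other three are \emph{protected}:
\begin{itemize}
\item $\fld{sign}$ is a single bit;
\item $\fld{err}$ has the same length as $\fld{cell}$;
\item $\fld{inh}$ codes an element of $T\cup\{\star,\#\}$, with $\star$ coded by zero.
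\end{itemize}
Let $W$ be the set of $v$ in which $\fld{sign}$ and $\fld{err}$ vanish, $\fld{cell}$ codes a cell $u$, $\fld{next}$ codes a cell following $u$, and $\fld{inh}$ codes $\inn(u)$.

All this takes $m=O(e)$ bits, with a constant depending only on $|T|$. Let $M$ be the least power of $2$ with $M\ge m$, and put $j_0=m+2$. We choose the least $e$ for which
\begin{equation}\label{size}
2j_0+M<d/4.
\end{equation}
Then $M$ divides $d$, and $J$ contains $j_0,\dots,j_0+M$.

For $v\in W$, let $\mathbf e(v)$ be the basis vector of $V$ whose index is congruent modulo $M$ to the clock of $\fld{cell}(v)$. We put $\mathbf e(v)=0$ if there is no such index or if $\fld{cell}(v)$ is a spacer. Define a table $\Phi$ which vanishes off $W$, and for $v\in W$ let $\Phi_j(v)$ be the sum of the following terms.
\begin{itemize}
\item If $j\in\fld{note}(v)$ and $j>0$: the projection of $\mathbf e(v)$ to the free fields.
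\item If $j\in\fld{note}(v)$ and $j<0$: the projection of $\mathbf e(v)$ to the free fields and $\fld{inh}$.
\item If $j=j_0$: the vector with $\fld{sign}=1$, $\fld{err}=\fld{next}(v)$, $\fld{inh}=\out(\fld{cell}(v))$, and all other fields zero.
\item If $j=j_0+1$: the vector with $\fld{sign}=1$, $\fld{err}=\fld{cell}(v)$, and all other fields zero.
\end{itemize}
Let $\mathcal F$ be the space of all tables with values in $F$, and put
\[
\Lambda=(\Phi+\mathcal F)\cup(\bar\Phi+\mathcal F).
\]
Over $\mathbb F_2$, a union of two cosets of a subspace is an affine space. Also $\Lambda$ is mirror invariant, and $\mathcal F\subset\Lambda_0$ contains nonzero tables vanishing on $W$, since $W\ne V$. So we have a cascade, computable from the tile system. We will use the shifts $\sigma_0=0$, $\sigma_{n+1}=\sigma_n+j_0d^n$.

\begin{lema}\label{sound}
A solution gives rows of cells $\rho_0,\rho_1,\dots$ with the following properties. If $\rho_n$ has its top flag raised, then $\rho_{n+1}$ has its bottom flag raised. Otherwise the strip of $\rho_{n+1}$ can be stacked on that of $\rho_n$. If the solution has period $P$, so does every $\rho_n$.
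\end{lema}

\begin{proof}
Let $\chi(t)=1$ if $\phi^t\in\Phi+\mathcal F$, and $\chi(t)=0$ otherwise. By the forward sum in \eqref{rec},
\[
0=\fld{sign}(v_1(t))=\chi(t+j_0)+\chi(t+j_0+1).
\]
So $\chi$ is constant. Replacing $\phi^t$ by $\overline{\phi^{-t}}$ and $v_n(t)$ by $v_n(-t)$ gives another solution, so we may assume $\chi=1$.

Put $U_n(t)=\fld{cell}(v_n(t-\sigma_n))$. The field $\fld{err}$ of the forward sum vanishes, so $\fld{next}(v_n(t))=\fld{cell}(v_n(t+d^n))$ for all $t$. Hence $U_n(t+d^n)$ follows $U_n(t)$. The field $\fld{inh}$ of the forward sum gives
\begin{equation}\label{io}
\inn(U_{n+1}(t))=\out(U_n(t)).
\end{equation}
Let $\rho_n(i)=U_n(id^n)$. This is a row of cells, and $\inn(\rho_{n+1}(i))=\out(\rho_n(di))$. This proves the assertion about the flags.

Suppose the top flag of $\rho_n$ is not raised. Then $\rho_{n+1}(i)$ is a spacer exactly when $\rho_n(di)$ is. Each run of $\rho_n$ contains exactly one index divisible by $d$. So the non-spacers of $\rho_{n+1}$ correspond in order to the runs of $\rho_n$, and the tile $s_0$ of each is the tile $s_e$ of the corresponding run. Thus the strips can be stacked. The assertion about periods is clear.
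\end{proof}

For the converse we must fill in the notes. The point is that twelve intervals are enough at every level.

\begin{lema}\label{complete}
Let $\tau$ be a strip of height $eh$, and let $\theta\in\{1,2\}$. There are maps $v_0,\dots,v_{h-1}:\Z\to W$ which satisfy \eqref{rec} for $n<h-1$, with $\phi^t=\Phi$ for all $t$. The tag of $v_n(t)$ is $0$ for $n<h-1$, and $\theta$ for $n=h-1$.

If $\tau$ is closed and each $\tau_i$ has period $2^{eh-i}$, then in addition every $v_n$ has period $d^h+1$, the map $v_0$ takes values in $F$, and both sums in \eqref{rec} vanish for $n=h-1$.
\end{lema}

\begin{proof}
Let $P=d^h+1$, and write $t=qP+r$ with $0\le r\le d^h$. Call $t$ a \emph{gap} if $r=d^h$. Otherwise put
\[
\kappa_n(t)=\lfloor(qd^h+r)/d^n\rfloor,
\]
and for $0\le n<h$ let $U_n(t)$ be the cell with clock $\kappa_n(t)\bmod d$ and tiles
\[
s_i=\tau_{en+i}\bigl(\lfloor\kappa_n(t)/2^i\rfloor\bigr).
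\]
For a gap $t$, let $U_n(t)$ be the spacer with the tiles of $U_n(t-1)$. If $\tau$ is closed, raise the bottom flags for $n=0$ and the top flags for $n=h-1$. No other flag is raised.

Each fiber of $\kappa_n$ consists of $d^n$ consecutive integers, so a progression of step $d^n$ meets it exactly once. A gap lies between a fiber with clock $d-1$ and one with clock $0$. Hence $U_n(t+d^n)$ always follows $U_n(t)$. Also \eqref{io} holds for $n<h-1$.

Let $Y_n(t)\in W$ have $\fld{cell}=U_n(t)$, $\fld{next}=U_n(t+d^n)$ and the prescribed tag. This determines everything except the note. We will set $v_n(t)=Y_n(t+\sigma_n)$. Then \eqref{rec} becomes
\begin{equation}\label{rec3}
Y_{n+1}(t)=\sum_{j\in\pm J}\Phi_j\bigl(Y_n(t+(j-j_0)d^n)\bigr)
\end{equation}
for each of the two signs.

We define the notes by downward induction. At level $h-1$ they are empty. Suppose $Y_{n+1}$ is defined. For each $t$, each coordinate $i$ of $V$ and each sign, let $j\in\pm J$ have the least absolute value such that, for $s=t+(j-j_0)d^n$, the cell $U_n(s)$ is a non-spacer with clock $\equiv i\pmod M$. We say that $s$ \emph{serves} $t$ through $j$. Among $M+1$ consecutive cells of a row there is at most one spacer, so $j$ exists and $|j|\le j_0+M$. We put $j$ in the note of $Y_n(s)$ exactly when the $i$-th coordinate of $Y_{n+1}(t)$ is $1$. There is no conflict, because $s$ and $j$ determine $t$ and $i$.

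With these notes, both sums in \eqref{rec3} have the correct free fields. The backward sum also has the correct $\fld{inh}$, and its $\fld{sign}$ and $\fld{err}$ are zero. In the forward sum,
\[
\fld{sign}=1+1=0,\qquad \fld{err}=\fld{next}(Y_n(t))+\fld{cell}(Y_n(t+d^n))=0,
\]
and $\fld{inh}=\out(U_n(t))$, which is correct by \eqref{io}. So \eqref{rec3} holds, provided that the notes fit in their field.

To see that they do, put
\[
r_n=\tfrac14(d^{n+1}+\dots+d^h)\le d^h/2.
\]
Call $t$ \emph{$n$-regular} if there is no gap $p\equiv t\pmod{d^n}$ with $|p-t|\le r_n$. Along with the construction we prove:
\begin{equation}\label{reg}
\text{for $n$-regular $t$, the vector $Y_n(t)$ depends only on $\kappa_n(t)$.}
\end{equation}
If $t$ is $n$-regular and $|k|\le d/4$, then $t+kd^n$ is not a gap, and
\[
\kappa_n(t+kd^n)=\kappa_n(t)+k.
\]
This gives \eqref{reg} for $n=h-1$. For $n<h-1$ these points are also $(n+1)$-regular, since $r_n=r_{n+1}+d^{n+1}/4$. By \eqref{size}, the vector $Y_n(t)$ is determined by the values of $U_n$ and $Y_{n+1}$ at these points. Since $\kappa_{n+1}=\lfloor\kappa_n/d\rfloor$, assertion \eqref{reg} for $n+1$ implies it for $n$.

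Now fix $n<h-1$, a point $s$ and a sign. The $j$ of this sign through which $s$ serves form an interval with at most $M+1\le d$ elements. The points served form a progression of step $d^n$ and diameter less than $d^{n+1}$. They are distinct modulo $d^{n+1}$, so each gap spoils the $(n+1)$-regularity of at most one of them. The gaps that can do so lie in an interval of length less than $d^{n+1}+d^h<2P$. Hence at most two of the points served fail to be $(n+1)$-regular. On the others, $\kappa_{n+1}$ is monotone and takes at most two values. By \eqref{reg} for $n+1$, the progression splits into at most six consecutive pieces on which $Y_{n+1}$ is constant. So each sign contributes at most six intervals to the note of $Y_n(s)$, as required.

Finally, suppose $\tau$ is closed and has the stated periods. Then each $U_n$ has period $P$. So has each $Y_n$, because the rule for the notes commutes with translations. At level $0$ we have $\fld{inh}=\star=0$, so $v_0$ takes values in $F$. At level $h-1$ the notes are empty and $\out=\star=0$, so the computation above shows that both sums vanish.
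\end{proof}

We can now prove Lemma~\ref{sim}(1). Suppose $T_+=\emptyset$. Then no top flag can be raised, and by Lemma~\ref{sound} a solution gives strips of all heights. Conversely, if there are strips of all heights, Lemma~\ref{complete} solves \eqref{rec} up to any given level. Each equation involves finitely many unknowns, all in the finite set $W$. So a solution exists by compactness.

For (2), consider the tile system of Lemma~\ref{seed}. Suppose there is a solution with period $P$. Then the bottom row of tiles of each $\rho_n$ has a period at most $P$. By Lemma~\ref{seed}(3), only boundedly many strips can be stacked on that of $\rho_n$. So by Lemma~\ref{sound}, infinitely many rows have their top flag raised. If $\rho_n$ and $\rho_{n'}$ are two successive such rows, the strips of $\rho_{n+1},\dots,\rho_{n'}$ stack to a closed strip. Hence $\mathcal M$ halts.

Conversely, suppose $\mathcal M$ halts. Take a closed strip of height $eh$ as in Lemma~\ref{seed}(2). Let $v_n^{(1)}$ and $v_n^{(2)}$ be given by Lemma~\ref{complete} for $\theta=1,2$, and let $P=d^h+1$. Put
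\[
v_n(t)=v^{(1)}_n(t),\qquad v_{h+n}(t)=v^{(2)}_n(-t)\qquad(0\le n<h),
\]
and extend by $v_{n+2h}=v_n$. Since $d^h\equiv-1\pmod P$, equation \eqref{rec} with the table $\Phi$ holds whenever $h$ does not divide $n+1$. At the remaining levels both sums vanish, and we repair them by using the freedom in the tables. For $t\in\Z$ define $\Psi^t$ by
\[
\Psi^t_j(v)=v_{\theta h}\bigl(t-jd^{\theta h-1}\bigr)\quad\text{if } j=\pm j_0\text{ and }\fld{tag}(v)=\theta\in\{1,2\},
\]
and $\Psi^t_j(v)=0$ otherwise. The maps $v_h$ and $v_{2h}$ take values in $F$, so $\phi^t=\Phi+\Psi^t$ belongs to $\Lambda$. The added term has no effect on the levels with tag $0$. At level $\theta h-1$ it makes both sums equal to $v_{\theta h}(t)$. So \eqref{rec} holds for $n<2h$, and since $d^{2h}\equiv1\pmod P$, it holds for all $n$. This is a solution with period $P$. Lemma~\ref{sim} follows, and with it the Main Theorem. \qed

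\begin{thebibliography}{99}

\bibitem{B} L. Bartholdi, \emph{Automatic actions I. Bounded automata and orbits}, arXiv:2606.08101.

\bibitem{BE} L. Bartholdi and A. Erschler, \emph{Growth of permutational extensions}, Invent. Math. 189 (2012).

\bibitem{BKN} L. Bartholdi, V. Kaimanovich and V. Nekrashevych, \emph{On amenability of automata groups}, Duke Math. J. 154 (2010).

\bibitem{BM} L. Bartholdi and I. Mitrofanov, \emph{The word and order problems for self-similar and automata groups}, Groups Geom. Dyn. 14 (2020).

\bibitem{BNZ} L. Bartholdi, V. Nekrashevych and T. Zheng, \emph{Growth of groups with linear Schreier graphs}, preprint (2022).

\bibitem{BP} L. Bartholdi and F. Pochon, \emph{On growth and torsion of groups}, Groups Geom. Dyn. 3 (2009).

\bibitem{Be} C. H. Bennett, \emph{Logical reversibility of computation}, IBM J. Res. Develop. 17 (1973).

\bibitem{BBSZ} I. Bondarenko, N. Bondarenko, S. Sidki and F. Zapata, \emph{On the conjugacy problem for finite-state automorphisms of regular rooted trees}, Groups Geom. Dyn. 7 (2013).

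\bibitem{BW} I. Bondarenko and J. Ph. W\"achter, \emph{On orbits and the finiteness of bounded automaton groups}, Internat. J. Algebra Comput. 31 (2021).

\bibitem{BuP} K.-U. Bux and R. P\'erez, \emph{On the growth of iterated monodromy groups}, Contemp. Math. 394 (2006), 61--76.

\bibitem{DRS} B. Durand, A. Romashchenko and A. Shen, \emph{Fixed-point tile sets and their applications}, J. Comput. System Sci. 78 (2012).

\bibitem{F} D. Francoeur, \emph{On the subexponential growth of groups acting on rooted trees}, Groups Geom. Dyn. 14 (2020).

\bibitem{Ga} P. G\'acs, \emph{Reliable computation with cellular automata}, J. Comput. System Sci. 32 (1986).

\bibitem{Gi1} P. Gillibert, \emph{The finiteness problem for automaton semigroups is undecidable}, Internat. J. Algebra Comput. 24 (2014).

\bibitem{Gi2} P. Gillibert, \emph{An automaton group with undecidable order and Engel problems}, J. Algebra 497 (2018).

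\bibitem{G1} R. I. Grigorchuk, \emph{On Burnside's problem on periodic groups}, Funktsional. Anal. i Prilozhen. 14 (1980).

\bibitem{G2} R. I. Grigorchuk, \emph{Degrees of growth of finitely generated groups and the theory of invariant means}, Izv. Akad. Nauk SSSR Ser. Mat. 48 (1984).

\bibitem{GNS} R. I. Grigorchuk, V. V. Nekrashevych and V. I. Sushchanskii, \emph{Automata, dynamical systems, and groups}, Proc. Steklov Inst. Math. 231 (2000), 128--203.

\bibitem{HM} M. Hlushchanka and D. Meyer, \emph{Exponential growth of some iterated monodromy groups}, Proc. Lond. Math. Soc. 116 (2018).

\bibitem{Ka} J. Kari, \emph{The tiling problem revisited}, in: Machines, Computations, and Universality, Lecture Notes in Comput. Sci. 4664, Springer, 2007, 72--79.

\bibitem{Lo} M. Lothaire, \emph{Combinatorics on Words}, Addison-Wesley, 1983.

\bibitem{Ma} M. Margenstern, \emph{The domino problem of the hyperbolic plane is undecidable}, Theoret. Comput. Sci. 407 (2008).

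\bibitem{N1} V. Nekrashevych, \emph{Self-Similar Groups}, Math. Surveys Monogr. 117, Amer. Math. Soc., 2005.

\bibitem{N2} V. Nekrashevych, \emph{Palindromic subshifts and simple periodic groups of intermediate growth}, Ann. of Math. 187 (2018).

\bibitem{Ro} R. M. Robinson, \emph{Undecidable tiling problems in the hyperbolic plane}, Invent. Math. 44 (1978).

\bibitem{Si} S. Sidki, \emph{Automorphisms of one-rooted trees: growth, circuit structure, and acyclicity}, J. Math. Sci. 100 (2000).

\bibitem{SV} Z. \v Suni\'c and E. Ventura, \emph{The conjugacy problem in automaton groups is not solvable}, J. Algebra 364 (2012).

\bibitem{WZ} S. Wang and G. Zhang, \emph{Polynomial curve systems are exponentially decaying}, arXiv:2601.04871.

\end{thebibliography}

\end{document}
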